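# Algebraic approximation of Kähler minimal models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Campana and Peternell conjectured that every minimal compact Kähler variety has arbitrarily small projective deformations. We prove this for all good minimal models, in every dimension and every Kodaira dimension. More generally, we prove it for every compact Kähler klt pair whose log canonical bundle is pulled back from a projective variety. Combined with the recently announced Kähler abundance theorem, this gives the full conjecture. The corresponding statement for log canonical pairs is false.

## 1. Introduction

An *algebraic approximation* of a compact complex variety $X$ is a deformation of $X$ with projective fibres arbitrarily close to the central one. Kodaira proved that every compact Kähler surface has one [Kod]. Voisin found counterexamples in every dimension at least four [V1]. She also found uniruled Kähler manifolds with no approximable smooth bimeromorphic model [V2]. The expected positive statement is the following (see [CHL], [BGL]).

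**Conjecture (Campana–Peternell).** Every minimal compact Kähler variety, that is, one with terminal singularities and nef canonical class, has an algebraic approximation.

### Previous results

- Lin proved that compact Kähler threefolds have algebraic approximations [L1], following Graf's work in Kodaira dimension zero [Gr].
- Bakker, Guenancia and Lehn proved the conjecture for klt varieties with numerically trivial canonical class [BGL, Theorem B].
- Cao treated manifolds with Hermitian semipositive anticanonical bundle [Cao].
- Claudon, Höring and Lin treated smooth torus fibrations and certain elliptic fibrations [CHL]. Lin treated fibrations in abelian varieties over a curve [L2] and manifolds of algebraic dimension $\dim X-1$ [L3].
- Jiang and Li recently settled the related question about fundamental groups: every Kähler group is projective [JL].

To my knowledge, the conjecture has remained open in every dimension at least four, even for manifolds with semiample canonical bundle.

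### New results

All boundaries $\Delta$ are effective $\mathbb Q$-divisors. A deformation is *locally trivial* if it is a product locally on its total space.

**Theorem A.** *Let $(X,\Delta)$ be a compact Kähler klt pair and $f:X\to B$ a holomorphic map to a projective variety. Suppose that*
$$\mathcal O_X(m(K_X+\Delta))\cong f^*M$$
*for some $m\geq1$ and some line bundle $M$ on $B$. Then there exist*

- *a locally trivial deformation $\mathcal X\to S$ of $X=X_0$ over a ball,*
- *a holomorphic map $\mathcal X\to B$ extending $f$, and*
- *a simultaneous resolution $\mathcal Y\to\mathcal X$ with Kähler fibres $Y_s$,*

*such that $X_s$ and $Y_s$ are projective for all $s$ in a dense subset of $S$.*

There is no assumption on the dimension of $B$ or on the degenerate fibres. The case where $B$ is a point and $\Delta=0$ corresponds to [BGL, Theorem B], which we do not use.

**Corollary B.** *If $(X,\Delta)$ is a compact Kähler klt pair and $K_X+\Delta$ or $-(K_X+\Delta)$ is semiample, then $X$ has a locally trivial algebraic approximation. In particular, the Campana–Peternell conjecture holds for all good minimal models.*

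Theorem A and Corollary B rely only on published results. Section 7 shows that both fail for log canonical pairs.

The next corollary also uses two statements from 2026 preprints, which I take as black boxes.

- **(Ab)** If $(X,\Delta)$ is a compact Kähler klt pair and $K_X+\Delta$ is nef, then it is semiample. This is contained in [OAI, Theorem 1.2], where it is deduced from Iitaka subadditivity for projective varieties. See [HL1, §1] for the sources of that subadditivity.
- **(MM)** Every non-uniruled compact Kähler manifold is bimeromorphic to a compact Kähler klt variety with semiample canonical class. This combines [Ou] with a theorem of Hacon–Wang that uses (Ab). See [HL1, §§1–2] and [HL2].

**Corollary C.**

1. *Given (Ab), the Campana–Peternell conjecture holds in all dimensions. More generally, $X$ has a locally trivial algebraic approximation whenever $(X,\Delta)$ is compact Kähler klt and $K_X+\Delta$ is nef.*
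2. *Given (MM), every non-uniruled compact Kähler manifold is bimeromorphic to a compact Kähler manifold that has an algebraic approximation.*

### Method

Our proof has three ingredients, which have parallels in the scheme that Liu, Rao and Yang [LRY], following Tian and Todorov, use for Calabi–Yau manifolds.

1. Hodge theory for $(n,q)$-forms with values in a semipositive bundle gives $L^2$ bounds whose constants do not depend on the metric. Moreover, $\bar\partial$-harmonic forms of this type are $\nabla'$-harmonic.
2. Contraction with a volume form expresses brackets through $\partial$.
3. The integrability equation is solved recursively, and Hodge theory removes each obstruction.

We apply the first two ingredients locally over $B$, where a multivalued volume form exists. Because the bounds are uniform, we can let a metric on a resolution degenerate to the given metric on the singular space $X$. This identifies $R^1f_*\mathcal O_X$ and $R^2f_*\mathcal O_X$ with sheaves of commuting vertical vector fields and Poisson bivectors, including over the degenerate fibres. The harmonic theory here follows Takegoshi [Tak].

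One recursion then integrates both kinds of fields together. It combines Kodaira's twisting of elliptic fibrations with Hitchin's deformations of Poisson manifolds [Hit]. A relative version of Green's density criterion ([V3, §5.3.4]; see also [Buc]) completes the proof.

## 2. Conventions and standard facts

A smooth function or form on a normal space is one that is locally the restriction of a smooth function or form under an embedding in some $\mathbb C^N$. We identify it with its restriction to the regular locus. Kähler forms have smooth strictly plurisubharmonic potentials in such embeddings.

The sheaves $\mathcal A^{0,q}$ of smooth forms are fine. Hence for $W\subset X$ open there is a natural map
$$H^q(W,\mathcal O_X)\longrightarrow H^q(\mathcal A^{0,\bullet}(W),\bar\partial).$$
A closed form *represents* $\eta$ if its class is the image of $\eta$. We do not need this map to be bijective. It is compatible with pullback, and on a manifold it is the Dolbeault isomorphism.

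We use the following facts.

**(F1)** Reduced complex spaces have a functorial resolution. It commutes with smooth morphisms, is an isomorphism over the regular locus, and is projective over relatively compact open sets [Kol, Theorem 3.45]. If $\mu$ is projective, $L$ is $\mu$-ample and $\omega$ is Kähler, then over a relatively compact open set $\mu^*[\omega]+\varepsilon c_1(L)$ is Kähler for small $\varepsilon>0$.

**(F2)** The underlying space of a klt pair has rational singularities. If $X$ is a compact Kähler variety with rational singularities, then:

- (a) $H^2(X,\mathbb C)\to H^2(X,\mathcal O_X)$ is surjective, because the $(0,2)$-classes of a resolution come from $X$ [BL, §2];
- (b) small deformations of $X$ are Kähler [Bin], [N1, Proposition 5];
- (c) if $X$ is Moishezon, then it is projective [N2].

**(F3)** If $Z$ is a Kähler manifold and $\rho:Z\to W$ is proper and generically finite on each component, then $R^j\rho_*K_Z=0$ for $j>0$. This is Grauert–Riemenschneider vanishing; see [Tak].

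**(F4)** If a manifold $Z$ is proper over a Stein space, then $H^q(Z,K_Z)$ is Hausdorff. Thus an $L^2_{\rm loc}$ limit of $\bar\partial$-exact $(n,q)$-forms is $\bar\partial$-exact; see [CDM, §2].

**(F5)** A compact complex space has a semiuniversal locally trivial deformation [FK]. For a proper flat family $\mathcal X\to D$, the functor of morphisms from its fibres to $B$ is represented by an open subspace of the relative Douady space of $\mathcal X\times B$ over $D$ [Pou].

**Setting for Sections 3–6.** Let $(X,\Delta)$ and $f$ be as in Theorem A. We may assume $n=\dim X\geq2$. By Stein factorization we may assume $f_*\mathcal O_X=\mathcal O_B$. Put
$$X^\circ=X_{\rm reg}\setminus\operatorname{Supp}\Delta,\qquad X_U=f^{-1}(U),\qquad X_U^\circ=X_U\cap X^\circ .$$

Fix a Kähler form $\omega$. Choose a finite ordered Stein cover $\mathfrak U=\{W_i\}$ of $X$ such that
$$\omega=\sqrt{-1}\,\partial\bar\partial\varphi_i\ \text{ on }W_i,\qquad \varphi_j-\varphi_i=h_{ij}+\overline{h_{ij}},\qquad h_{ij}\in\mathcal O(W_{ij}).$$
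The Čech cocycle $w=\delta h$ is holomorphic and purely imaginary, so it is locally constant. On a resolution $\mu$ of $X$, its class pulls back to $\pm\sqrt{-1}\,[\mu^*\omega]$. Put
$$\lambda=[dh_{ij}]\in H^1(X,\Omega_X^1),$$
where $\Omega^\bullet_X$ denotes Kähler differentials.

Suppose $M$ is trivial on an open set $U\subset B$. Then $\mathcal O(m(K_X+\Delta))$ has a generator $\Theta$ on $X_U$. On $X_U^\circ$, the nowhere vanishing holomorphic $n$-form $\Omega=\Theta^{1/m}$ is locally defined up to a root of unity. The measure
$$\nu=(\sqrt{-1})^{n^2}\,\Omega\wedge\overline\Omega$$
is well defined. The klt condition says that $\nu$ has finite mass near every point of $X_U$.

## 3. Vertical polyvector fields commute

Let $I_\Delta$ be the radical ideal of $\operatorname{Supp}\Delta$. For $q\geq1$, let $\mathcal T^q\subset\mathcal Hom(\Omega_X^q,\mathcal O_X)$ consist of the sections $P$ that are

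- *vertical*: $P(da_1\wedge\dots\wedge da_q)=0$ whenever $a_1\in f^{-1}\mathcal O_B$;
- *logarithmic*: $P(da_1\wedge\dots\wedge da_q)\in I_\Delta$ whenever $a_1\in I_\Delta$.

By normality, a holomorphic $q$-vector field with these properties outside an analytic set of codimension two extends uniquely to a section of $\mathcal T^q$. In particular $\mathcal T^p\wedge\mathcal T^q\subset\mathcal T^{p+q}$. Put
$$\mathcal P^q=f_*\mathcal T^q .$$

For any section $P$ of $\mathcal Hom(\Omega^q_X,\mathcal O_X)$, lowering indices with $\omega$ gives the $(0,q)$-form
$$P^\flat=\sum_{a_1<\dots<a_q}P^{a_1\dots a_q}\,\zeta_{a_1}\wedge\dots\wedge\zeta_{a_q},$$
where $P^{a_1\dots a_q}=P(dz_{a_1}\wedge\dots\wedge dz_{a_q})$ and $\zeta_a=\bar\partial(\partial_a\varphi_i)$. This formula is valid both in coordinates on $X_{\rm reg}$ and in the coordinates of a local embedding. Hence $P^\flat$ is smooth on $X$, and
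$$\bar\partial P^\flat=0,\qquad P\big(\overline{P^\flat}\big)=|P|_\omega^2 .\tag{3.1}$$
For $q=0$ we put $P^\flat=P$.

Let $U$ and $\Omega$ be as in Section 2. On $X_U^\circ$, choose local coordinates with $\Omega=dz_1\wedge\dots\wedge dz_n$ and put
$$(\operatorname{div}P)^{a_2\dots a_q}=\sum_a\partial_aP^{aa_2\dots a_q}.$$
This is independent of the coordinates, since $(\operatorname{div}P)\lrcorner\Omega=\pm\partial(P\lrcorner\Omega)$. For holomorphic functions $a_2,\dots,a_q$, antisymmetry gives
$$(\operatorname{div}P)(da_2\wedge\dots\wedge da_q)=\operatorname{div}v,\qquad v=P(d(\cdot)\wedge da_2\wedge\dots\wedge da_q).\tag{3.2}$$

Suppose $P\in\mathcal T^q$, so that $v\in\mathcal T^1$. At a point where $X$ and $\operatorname{Supp}\Delta=\{z_1=0\}$ are both smooth, we have
$$\Omega=(\text{unit})\cdot z_1^{-\gamma}\,dz_1\wedge\dots\wedge dz_n,\qquad 0<\gamma<1.\tag{3.3}$$
Since $z_1$ divides $v(z_1)$, the function $\operatorname{div}v$ is holomorphic there. By (3.2) and normality, $\operatorname{div}P$ extends to a section of $\mathcal Hom(\Omega_X^{q-1},\mathcal O_X)$.

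**Lemma 3.1.** *Let $P\in\mathcal P^q(U)$, and let $\beta$ be a smooth $(q-1,0)$-form with compact support in $X_U$. Then*
$$\int_{X_U^\circ}\big(P(\partial\beta)+(\operatorname{div}P)(\beta)\big)\,\nu=0.$$

*Proof.* By a partition of unity we may assume $\beta=\psi\,da_2\wedge\dots\wedge da_q$, with the $a_j$ holomorphic and $\psi$ smooth of small support. With $v$ as in (3.2), we must show
$$\int(v\psi+\psi\operatorname{div}v)\,\nu=0.\tag{3.4}$$
The integrand is $d(\psi\,v\lrcorner\nu)$. So (3.4) holds if $\psi$ has compact support in $X_U^\circ$.

Let $g_1,\dots,g_k$ generate the radical ideal of $X\setminus X^\circ$ near $\operatorname{Supp}\psi$, and put $\sigma=\sum|g_j|^2$. The field $v$ preserves $I_\Delta$. It also preserves the radical ideal of $X_{\rm sing}$, because its local flow acts by automorphisms of $X$. Therefore $|v\sigma|\leq C\sigma$ on $\operatorname{Supp}\psi$.

Choose a smooth function $\vartheta$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Apply (3.4) to $\vartheta(\sigma/\varepsilon)\psi$. The functions $v(\vartheta(\sigma/\varepsilon))$ are uniformly bounded on $\operatorname{Supp}\psi$ and tend to zero pointwise on $X^\circ$ as $\varepsilon\to0$. Since $\nu$ has locally finite mass, dominated convergence gives (3.4) for $\psi$. ∎

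**Proposition 3.2.** *Every section of $\mathcal P^q$ is divergence free. The Schouten bracket $\mathcal P^p\times\mathcal P^q\to\mathcal P^{p+q-1}$ is zero for all $p,q\geq1$.*

*Proof.* Let $P\in\mathcal P^q(U)$ and $Q=\operatorname{div}P$. Take a smooth function $\chi\geq0$ with compact support in $U$, and put $\beta=(\chi\circ f)\,\overline{Q^\flat}$. It has compact support because $f$ is proper. By (3.1),
$$\partial\beta=\partial(\chi\circ f)\wedge\overline{Q^\flat}.$$
Since $P$ is vertical, $P(\partial\beta)=0$. Lemma 3.1 gives $\int(\chi\circ f)|Q|^2_\omega\,\nu=0$. Hence $Q=0$.

On $X_U^\circ$ we have the Tian–Todorov identity for polyvector fields,
$$\pm[P,P']=\operatorname{div}(P\wedge P')-\operatorname{div}P\wedge P'-(-1)^{q}P\wedge\operatorname{div}P'.$$
If $P'\in\mathcal P^p(U)$, then $P\wedge P'\in\mathcal P^{p+q}(U)$. So all three terms on the right vanish. ∎

Thus sections of $\mathcal P^1$ commute with one another and preserve all sections of $\mathcal P^2$. Every section of $\mathcal P^2$ is a Poisson structure.

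## 4. A Lefschetz isomorphism

For $q=1,2$, define a morphism of sheaves on $B$ by
$$\Phi_q:\mathcal P^q\longrightarrow R^qf_*\mathcal O_X,\qquad P\longmapsto P(\lambda^q).$$

The class $P(\lambda^q)$ is represented by $\pm q!\,P^\flat$. For $q=1$ this follows from
$$P(dh_{ij})=P\varphi_j-P\varphi_i,\qquad \bar\partial(P\varphi_i)=P^\flat .$$
For $q=2$, put $A_{ij}=P(\partial\varphi_i\wedge\partial\varphi_j)$ and $C_i=\sum_{a,b}P^{ab}(\partial_b\varphi_i)\zeta_a$. These are smooth, and
$$P(dh_{ij}\wedge dh_{jk})=(\delta A)_{ijk},\qquad \bar\partial A_{ij}=C_j-C_i,\qquad \bar\partial C_i=-2P^\flat .$$

**Theorem 4.1.** *The maps $\Phi_1$ and $\Phi_2$ are isomorphisms.*

*Proof of injectivity.* Suppose a germ $P$ lies in the kernel. Over a small $U$ we then have $P^\flat=\bar\partial\alpha$ with $\alpha$ smooth on $X_U$. Apply Lemma 3.1 to $\beta=(\chi\circ f)\bar\alpha$, with $\chi$ as above. Since $P$ is vertical and divergence free, we get $\int(\chi\circ f)|P|^2_\omega\,\nu=0$. Hence $P=0$.

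*Proof of surjectivity.* Let $b\in B$, let $U'$ be a neighbourhood of $b$ on which $M$ is trivial, and let $\eta\in H^q(X_{U'},\mathcal O_X)$. We may shrink $U'$ freely.

**Step 1: a cyclic cover.** The $m$-th roots of $\Theta$ form an étale cover of $X_{U'}^\circ$, possibly disconnected, with group $\Gamma=\mathbb Z/m$. It extends to a finite normal cover of $X_{U'}$. Let $Z$ be the functorial resolution of this cover and $\rho:Z\to X_{U'}$ the induced map. After shrinking $U'$, (F1) and averaging give a $\Gamma$-invariant Kähler form $\omega_Z$ on $Z$.

The form $\Omega$ is single valued on $\rho^{-1}(X^\circ)$ and transforms by a character of $\Gamma$. It is locally square integrable on $Z$, so it is holomorphic on $Z$.

A local section of $\rho_*K_Z$ with the same character has the form $a\Omega$, where $a$ is holomorphic on $X^\circ$ and $|a|^2\nu$ has locally finite mass. Since $\Delta\geq0$, the function $a$ is locally square integrable on $X_{\rm reg}$. It therefore extends over $X_{\rm reg}$, and then over $X$ by normality. Thus $\mathcal O_X\cdot\Omega$ is a direct summand of $\rho_*K_Z$.

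For $U\subset U'$ open, put $Z_U=\rho^{-1}(X_U)$. By (F3), the map
$$H^q(X_U,\mathcal O_X)\longrightarrow H^q(Z_U,K_Z),\qquad \eta'\longmapsto\Omega\wedge\rho^*\eta'\tag{4.1}$$
is injective.

**Step 2: a uniform bound.** We may assume that $t=(t_1,\dots,t_N)$ embeds $U'$ as a closed subspace of the ball of radius $2$, with $t(b)=0$. Put $U=\{|t|<1\}$, and regard $t$ as a proper map from $Z_U$ to the unit ball. Let $\omega_{\mathbb B}$ be the Bergman metric of that ball. For $\varepsilon>0$,
$$\omega_\varepsilon=\rho^*\omega+\varepsilon(\omega_Z+t^*\omega_{\mathbb B})$$
is a complete $\Gamma$-invariant Kähler metric on $Z_U$. Write $\|\cdot\|_\varepsilon$ for the $L^2$ norm defined by $\omega_\varepsilon$ and the weight $e^{-|t|^2}$.

Represent $\eta$ by a smooth closed form $\alpha$ on $X_{U'}$, and put $e=\Omega\wedge\rho^*\alpha$. Both $\alpha$ and $\omega$ come from local embeddings, and $X_U\Subset X_{U'}$. Hence $|\alpha|_\omega$ is bounded on $X_U^\circ$. As $\omega_\varepsilon\geq\rho^*\omega$,
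$$\|e\|_\varepsilon^2\leq\int_{Z_U}|\rho^*\alpha|^2_{\omega_\varepsilon}\,\rho^*\nu\leq m\int_{X_U^\circ}|\alpha|^2_\omega\,\nu=:C<\infty .$$

Let $e_\varepsilon$ be the orthogonal projection of $e$ onto $\ker\bar\partial\cap\ker\bar\partial^*$. It is smooth, has the same character as $\Omega$, and satisfies $\|e_\varepsilon\|^2_\varepsilon\leq C$. The difference $e-e_\varepsilon$ lies in the closure of the range of $\bar\partial$. By (F4),
$$[e_\varepsilon]=[e]\quad\text{in }H^q(Z_U,K_Z).$$

**Step 3: the Bochner identity.** Write $e_\varepsilon=\omega_\varepsilon^q\wedge u_\varepsilon$. The $(n-q,0)$-form $u_\varepsilon$ is a universal constant multiple of $*e_\varepsilon$.

Since $\omega_\varepsilon$ is complete, there are exhausting cutoff functions whose gradients tend to zero uniformly. Apply the Bochner–Kodaira–Nakano identity [Dem, Chapters VII–VIII] to their products with $e_\varepsilon$. In the limit,
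$$\|\nabla'^*e_\varepsilon\|_\varepsilon^2+\big\langle[\sqrt{-1}\,\partial\bar\partial|t|^2,\Lambda]e_\varepsilon,e_\varepsilon\big\rangle_\varepsilon=0 .$$
Here $\nabla'^*=-*\bar\partial\,*$. The integrand of the second term is a positive multiple of $\sum_j|dt_j\wedge u_\varepsilon|^2$. Both terms therefore vanish, and
$$\bar\partial u_\varepsilon=0,\qquad dt_j\wedge u_\varepsilon=0\quad(1\leq j\leq N).\tag{4.2}$$

**Step 4: the limit.** On compact subsets of $Z^\circ=\rho^{-1}(X_U^\circ)$, the metrics $\omega_\varepsilon$ converge to the Kähler metric $\rho^*\omega$. By Step 2 and Montel's theorem, $u_\varepsilon$ converges locally uniformly on $Z^\circ$ along some sequence $\varepsilon\to0$.

The complement of $Z^\circ$ in $Z_U$ is a nowhere dense analytic set. Apply the maximum principle on small parallel discs whose boundaries avoid it. This shows that the sequence converges locally uniformly on all of $Z_U$.

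The limit $u$ is a holomorphic form on $Z_U$. It satisfies (4.2) and has the same character as $\Omega$. Moreover $e_\varepsilon\to\rho^*\omega^q\wedge u$ locally uniformly, so (F4) gives
$$[\rho^*\omega^q\wedge u]=[e].\tag{4.3}$$

**Step 5: descent.** On $Z^\circ$ write $u=P\lrcorner\Omega$. The holomorphic $q$-vector field $P$ is $\Gamma$-invariant, so it descends to $X_U^\circ$. It is vertical by (4.2).

Consider coordinates as in (3.3). There each branch of the normal cover is smooth and has the form $z_1=y^r$. Holomorphy of $u$ in the coordinates $(y,z_2,\dots,z_n)$ gives
$$|P^J|\leq C'|z_1|^{\gamma}\quad\text{if }1\in J,\qquad |P^J|\leq C'|z_1|^{\gamma+\frac1r-1}\quad\text{if }1\notin J .$$
The first exponent is positive and the second is greater than $-1$. Hence every $P^J$ extends holomorphically across $z_1=0$, and $z_1$ divides $P^J$ when $1\in J$. The remaining points of $X_U$ form an analytic set of codimension at least two. Thus $P\in\mathcal P^q(U)$.

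Finally, there is a pointwise identity $\omega^q\wedge(P\lrcorner\Omega)=c\,\Omega\wedge P^\flat$, where $c\neq0$ depends only on $n$ and $q$. By (4.3) and the injectivity of (4.1), $\eta|_{X_U}$ is a constant multiple of $P(\lambda^q)$. ∎

Consider the finite-dimensional vector space
$$V=H^1(B,\mathcal P^1)\oplus H^0(B,\mathcal P^2).$$
We regard $H^1(B,\mathcal P^1)$ as a subspace of $H^1(X,\mathcal T^1)$. Using the pairing $\mathcal T^1\otimes\Omega^1_X\to\mathcal O_X$, define
$$\Psi:V\to H^2(X,\mathcal O_X),\qquad \Psi(\xi,\pi)=\xi\cup\lambda+\pi(\lambda^2).$$

**Corollary 4.2.** $H^2(X,\mathcal O_X)=\Psi(V)+f^*H^2(B,\mathcal O_B)$.

*Proof.* Let $H^2(X,\mathcal O_X)=L^0\supset L^1\supset L^2$ be the Leray filtration. Then
$$L^0/L^1\subset H^0(B,R^2f_*\mathcal O_X),\qquad L^1/L^2\subset H^1(B,R^1f_*\mathcal O_X),\qquad L^2=f^*H^2(B,\mathcal O_B).$$
The image of $\pi(\lambda^2)$ in the first quotient is $\Phi_2(\pi)$. By multiplicativity of the Leray spectral sequence, $\xi\cup\lambda$ lies in $L^1$ and has image $\pm\Phi_1(\xi)$ in the second quotient. By Theorem 4.1, these classes exhaust both quotients. ∎

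## 5. The directions in $V$ are unobstructed

Let $\mathfrak a\subset\mathcal T^1$ be the image of $f^{-1}\mathcal P^1$. Refine $\mathfrak U$ so that the following hold.

- **(i)** Each element of a fixed basis of $H^1(B,\mathcal P^1)$ pulls back to a cocycle in $Z^1(\mathfrak U,\mathfrak a)$.
- **(ii)** $Z^2(\mathfrak U,\mathcal O_X)=Z^2(\mathfrak U,\mathbb C_X)+\delta C^1(\mathfrak U,\mathcal O_X)$.

Property (ii) holds for every sufficiently fine Stein cover, by (F2a). Its role is analogous to that of the solution $\beta=\bar\partial^*\mathbb G\,\partial e$ of $\bar\partial\beta=\partial e$ that drives the recursion in [LRY].

By (i), we obtain cocycles $v_{ij}(\xi)$ that depend linearly on $\xi$. For $(\xi,\pi)\in V$, define a cocycle of vector fields by
$$\kappa_{ij}(\xi,\pi)=v_{ij}(\xi)+\pi(dh_{ij}\wedge d(\cdot)).$$
Then
$$\Psi(\xi,\pi)=\big[\kappa_{ij}(\xi,\pi)(h_{jk})\big].\tag{5.1}$$

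**Theorem 5.1.** *There are a ball $0\in S\subset V$, a locally trivial deformation $\mathcal X\to S$ of $X$, and a map $\mathcal X\to B$ extending $f$, whose Kodaira–Spencer map at $0$ is $(\xi,\pi)\mapsto[\kappa_{ij}(\xi,\pi)]$.*

*Proof.* **Step 1: a sheaf of groups.** Let $s$ denote linear coordinates on $V$. Put $R=\mathbb C[[s]]$, with maximal ideal $\mathfrak m$. Let $\boldsymbol\pi$ and $\mathbf v_{ij}$ be the tautological bivector and cocycle. Both are linear in $s$.

By Proposition 3.2, $\{a,b\}=\boldsymbol\pi(da\wedge db)$ is an $R$-bilinear Poisson bracket on $\mathcal O_X[[s]]$. By the same proposition, $\mathfrak a$ is abelian and acts by derivations of this bracket. We can therefore form the sheaf of Lie algebras
$$\mathfrak g=\mathcal O_X[[s]]\oplus\mathfrak m\,\mathfrak a[[s]],\qquad [(a,v),(a',v')]=\big(\{a,a'\}+va'-v'a,\ 0\big).$$

Put $\mathfrak g_0=\mathfrak g$ and $\mathfrak g_r=\mathfrak m^r\mathcal O_X[[s]]$ for $r\geq1$. Then $[\mathfrak g,\mathfrak g_r]\subset\mathfrak g_{r+1}$ for all $r\geq0$, and $\mathfrak g$ is complete for this filtration. The Baker–Campbell–Hausdorff product $*$ thus makes $\mathfrak g$ a sheaf of groups.

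The subsheaf $\mathbb C_X[[s]]$ is central. It lies in the kernel of the Lie algebra homomorphism
$$\theta:\mathfrak g\to\mathfrak m\,\mathcal T^1[[s]],\qquad\theta(a,v)=\{a,\cdot\}+v.$$

**Step 2: the recursion.** We construct $G_{ij}=(H_{ij},\mathbf v_{ij})$ for $i<j$, with $H_{ij}\equiv h_{ij}\pmod{\mathfrak m}$, and a cocycle $c\in Z^2(\mathfrak U,\mathbb C_X[[s]])$, such that
$$G_{ij}*G_{jk}=c_{ijk}*G_{ik}\qquad(i<j<k).\tag{5.2}$$
The quotient $\mathfrak g/\mathfrak g_1$ is abelian and $\delta\mathbf v=0$. So $H=h$ and $c=w$ solve (5.2) modulo $\mathfrak g_1$.

Suppose (5.2) holds modulo $\mathfrak g_r$, where $r\geq1$. Then
$$G_{ij}*G_{jk}\equiv(c_{ijk}+e_{ijk})*G_{ik}\pmod{\mathfrak g_{r+1}},$$
where $e$ is a cochain of holomorphic functions that is homogeneous of degree $r$ in $s$.

Each $c_{ijk}+e_{ijk}$ is central modulo $\mathfrak g_{r+1}$. Computing $G_{ij}*G_{jk}*G_{kl}$ in two ways gives $\delta(c+e)\equiv0$. Since $\delta c=0$, it follows that $\delta e=0$. By (ii),
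$$e=c'+\delta b,$$
where $c'$ is a locally constant cocycle, and $c'$ and $b$ are homogeneous of degree $r$.

Replace $H$ by $H-b$ and $c$ by $c+c'$. Since $b$ is central modulo $\mathfrak g_{r+1}$, equation (5.2) now holds modulo $\mathfrak g_{r+1}$. The $\mathfrak m$-adic limit solves (5.2).

**Step 3: the formal family.** The operators $g_{ij}=\exp\theta(G_{ij})$ are $R$-algebra automorphisms of $\mathcal O_{W_{ij}}[[s]]$. They fix $f^{-1}\mathcal O_B$, because $\theta(G_{ij})$ is vertical. They satisfy
$$g_{ij}g_{jk}=g_{ik},\qquad g_{ij}\equiv1+\kappa_{ij}(s)\pmod{\mathfrak m^2}.$$
Gluing by the $g_{ij}$ gives compatible locally trivial deformations $X^{(r)}$ of $X$ over $R/\mathfrak m^{r+1}$, with compatible maps $X^{(r)}\to B$ extending $f$.

**Step 4: convergence.** Let $\mathcal X_D\to D$ be the semiuniversal locally trivial deformation of $X$. Let $D'\to D$ be the space of morphisms from its fibres to $B$, as in (F5), with base point $[f]$.

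By versality, the $X^{(r)}$ are induced by a formal map to $D$. Their maps to $B$ lift it to a formal map from $(V,0)$ to $(D',[f])$. By Artin's approximation theorem [Art], there is a holomorphic map germ $(V,0)\to(D',[f])$ that agrees with this formal map modulo $\mathfrak m^2$.

Pull back the universal family and morphism along this germ. The resulting family has the same first-order part as the formal one, so it has the stated Kodaira–Spencer map. ∎

## 6. Projective fibres are dense

Corollary 4.2 controls $H^2(X,\mathcal O_X)$ only modulo classes from the base. The following lemma shows that this is enough.

**Lemma 6.1.** *Let $Y$ be a connected compact Kähler manifold and $g:Y\to B$ a holomorphic map to a projective variety. Suppose there is $a\in H^2(Y,\mathbb Q)$ such that $a^{1,1}$ is Kähler and $a^{0,2}\in g^*H^2(B,\mathcal O_B)$. Then $Y$ is projective.*

*Proof.* Replace $B$ by $g(Y)$. Choose a projective resolution $B'\to B$ and a projective modification $Y'\to Y$, with $Y'$ smooth, such that $g$ lifts to $Y'\to B'$. Pull back $a$ and add a small rational multiple of a relatively ample class. By (F1), the hypotheses then hold for $Y'\to B'$. If $Y'$ is projective, then $Y$ is Kähler and Moishezon, hence projective. So we may assume that $B$ is smooth and $g$ is surjective.

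Write $a=k+g^*\beta$, with $k=a^{1,1}$ Kähler and $\beta\in H^2(B,\mathbb R)$. Let $d=\dim Y-\dim B$. By the projection formula,
$$v:=g_*(a^d)=g_*(k^d)\in\mathbb Q_{>0},\qquad g_*(a^{d+1})=g_*(k^{d+1})+(d+1)v\beta .$$
Therefore
$$a-\frac{g^*g_*(a^{d+1})}{(d+1)v}=k-\frac{g^*g_*(k^{d+1})}{(d+1)v}.$$
The left side is rational. The right side differs from $k$ by the pullback of a real $(1,1)$-class on $B$. Adding the pullback of a sufficiently ample class gives a rational Kähler class. Kodaira's embedding theorem applies. ∎

### Proof of Theorem A

Take the family $\mathcal X\to S$ of Theorem 5.1. We shrink $S$ as needed.

**Step 1: simultaneous resolution.** Let $\mu:\mathcal Y\to\mathcal X$ be the functorial resolution. Locally $\mathcal X$ is the product of $S$ with an open subset of $X$, and $\mu$ respects these products by (F1). Thus $p:\mathcal Y\to S$ is a proper submersion, and each $Y_s\to X_s$ is a resolution. Write $Y=Y_0$, and let $g_s:Y_s\to B$ be the induced maps.

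Let $\mathcal L$ be a $\mu$-ample line bundle on $\mathcal Y$. Fix $\varepsilon>0$ such that
$$a_0=[\mu^*\omega]+\varepsilon c_1(\mathcal L|_Y)$$
is Kähler. Identify every $H^2(Y_s,\mathbb Q)$ with $H^2(Y,\mathbb Q)$. By Kodaira–Spencer stability, the $Y_s$ are Kähler, and the $(1,1)$-part $a^{1,1}(s)$ of a real class $a$ is Kähler on $Y_s$ for $(s,a)$ near $(0,a_0)$.

The sheaf $R^2p_*\mathcal O_{\mathcal Y}$ is locally free and commutes with base change. Trivialize it, and define
$$F:S\times H^2(B,\mathcal O_B)\times H^2(Y,\mathbb R)\to H^2(Y,\mathcal O_Y),\qquad F(s,\beta,a)=a^{0,2}(s)-g_s^*\beta .$$
This is a smooth map, and $F(0,0,a_0)=0$.

**Step 2: the derivative of $F$.** Fix $\dot s\in V$, and let $X_\tau$ be the corresponding deformation over $\mathbb C[\tau]/(\tau^2)$. Its structure sheaf is glued by $1+\tau\kappa_{ij}(\dot s)$, from the $j$-th trivialization to the $i$-th.

Let $\tilde h_{ij}$ be the section equal to $h_{ij}$ in the $i$-th trivialization. Then
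$$(\delta\tilde h)_{ijk}=w_{ijk}+\tau\,\kappa_{ij}(\dot s)(h_{jk}).$$
By (5.1), the image of $[w]\in H^2(X,\mathbb C)$ in $H^2(X,\mathcal O_{X_\tau})$ is $-\tau\Psi(\dot s)$.

Pull this identity back to the corresponding first-order deformation of $Y$. Recall that $\mu^*[w]=\pm\sqrt{-1}\,[\mu^*\omega]$, and note that $c_1(\mathcal L)$ has type $(1,1)$ on every fibre. Hence the derivative of $F$ with respect to $(s,\beta)$ at $(0,0,a_0)$ is
$$(\dot s,\dot\beta)\longmapsto\mu^*\big(\pm\sqrt{-1}\,\Psi(\dot s)-f^*\dot\beta\big).$$
Since $X$ has rational singularities, $\mu^*:H^2(X,\mathcal O_X)\to H^2(Y,\mathcal O_Y)$ is an isomorphism. By Corollary 4.2, this derivative is surjective.

**Step 3: density.** Choose an open neighbourhood $\mathcal N$ of $(0,0,a_0)$ on which the derivative of $F$ in $(s,\beta)$ is surjective and $a^{1,1}(s)$ is Kähler. Shrink $S$ so that $(s,0,a_0^{1,1}(s))\in\mathcal N$ for all $s\in S$.

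Fix $s_*\in S$ and put $a_*=a_0^{1,1}(s_*)$. Then $F(s_*,0,a_*)=0$. Choose rational classes $a_l\to a_*$. By the implicit function theorem, for large $l$ there are points $(s_l,\beta_l)\to(s_*,0)$ with $F(s_l,\beta_l,a_l)=0$. Lemma 6.1 shows that $Y_{s_l}$ is projective.

The variety $X_{s_l}$ is therefore Moishezon. It has rational singularities by local triviality, and it is Kähler by (F2b). By (F2c) it is projective. Since $s_*$ was arbitrary, Theorem A follows. ∎

### Proofs of the corollaries

For Corollary B, apply Theorem A to the morphism defined by a globally generated multiple of $\pm(K_X+\Delta)$, with $M=\mathcal O(\pm1)$.

Corollary C(1) follows from (Ab) and Corollary B.

For Corollary C(2), let $X$ be the model given by (MM), and apply Theorem A to its pluricanonical morphism. The Kähler manifold $Y_0$ is bimeromorphic to the given manifold, and $\mathcal Y\to S$ is an algebraic approximation of $Y_0$. ∎

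## 7. The klt hypothesis cannot be weakened to log canonical

The following example is a variation on Voisin's constructions [V1], [V2].

**Proposition 7.1.** *There is a compact Kähler manifold $Q$ with a reduced simple normal crossing divisor $\Delta$ such that $K_Q+\Delta\sim0$ and no small deformation of $Q$ is projective.*

*Proof.* Take a complex torus $T$ of dimension $d\geq2$ with an endomorphism $\phi$ whose characteristic polynomial on $H_1(T,\mathbb Z)$ has no real root and has Galois group $\mathfrak S_{2d}$. Such tori exist, and none of them is projective [V1, §1].

Put $E=T^2$ and $A=E\times\widehat E$. For $\psi\in\operatorname{End}(E)$, let $L_\psi$ be the pullback of the Poincaré bundle by $\psi\times1$, and let $\ell_\psi=c_1(L_\psi)$. As alternating forms on $H_1(E,\mathbb Q)\oplus H_1(E,\mathbb Q)^*$,
$$\ell_\psi(x,y)=\ell_1(\tilde\psi x,y),\qquad\tilde\psi=(\psi,\psi^{\mathsf T}).$$

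Choose a finite set $\Sigma$ of isogenies of $E$ that contains $1$ and spans $M_2(\mathbb Q[\phi])$ over $\mathbb Q$. Let $Q$ be the fibre product over $A$ of the bundles $Q_\psi=\mathbb P(\mathcal O\oplus L_\psi)$, for $\psi\in\Sigma$. Let $\Delta$ be the sum of the pullbacks of their zero and infinity sections. Then $Q$ is Kähler and $K_Q+\Delta\sim0$.

The maps $Q\to Q_\psi\to A$ are bundles whose fibres are products of projective lines. They therefore extend to every small deformation of $Q$ [Ran], giving submersions $Q_t\to Q_{\psi,t}\to A_t$, where $A_t$ is the Albanese torus of $Q_t$.

The class $c_1(T_{Q_{\psi,t}/A_t})^2$ is the pullback of $\ell_\psi^2$. Hence $\ell_\psi^2$ has type $(2,2)$ on $A_t$. Let the complex structure $J$ of $A_t$ act on constant forms as a derivation. Then $\ell_\psi\wedge J\ell_\psi=0$. Since $\ell_\psi$ is nondegenerate and $\dim A\geq3$, wedging with $\ell_\psi$ is injective on $2$-forms. So $J\ell_\psi=0$, that is, $\ell_\psi$ has type $(1,1)$ on $A_t$.

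It follows that $\tilde\psi$ is a rational endomorphism of $A_t$ for every $\psi\in M_2(\mathbb Q[\phi])$. For the matrix units $e_{ij}$ we have
$$\tilde e_{12}\,\tilde e_{22}\,\tilde e_{21}=(e_{11},0).$$
The image of this endomorphism is a $d$-dimensional subtorus of $A_t$ on which $\phi$ acts with the same characteristic polynomial as on $T$. This subtorus is not projective, so $A_t$ is not projective. Since $A_t$ is the Albanese torus of $Q_t$, the manifold $Q_t$ is not projective either. ∎
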